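\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}

\title[The Tate conjecture and quotients of complex balls]{The Tate conjecture and divisors on arithmetic quotients of complex balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a compact congruence quotient of the complex $p$-ball attached to a Hermitian form. We prove the Tate conjecture for $S$, for every prime $\ell$, in each codimension outside $]\frac{p+1}{3},\frac{2p-1}{3}[$, together with its generalized form. This widens the range of Bergeron, Millson and Moeglin and settles all codimensions when $p=5$. In the remaining codimensions we determine the Tate classes for a positive density of primes $\ell$, and we prove that they are algebraic whenever a standard $L$-function has a pole. This covers the tempered part of the middle cohomology in every dimension. The new range is exactly the one in which divisors suffice: in every other codimension we construct Hodge classes that are Tate classes and are orthogonal to all products of divisors and to all special cycles. We also extend the known cases of the Hodge conjecture to arbitrary products of ball quotients. The proofs use the endoscopic classification for unitary groups, see \S\ref{status}.
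\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The varieties studied here are the compact quotients of the complex ball defined by Hermitian forms over CM fields. We start by fixing the data.

\subsection{} Let $E$ be a CM field with maximal totally real subfield $F\neq\Q$, and let $\A$ be the ring of ad\`eles of $F$. Let $V$ be a Hermitian space over $E$ of dimension $m=p+1\geq 3$, of signature $(p,1)$ at one real place $v_0$ and positive definite at the others. Put $G=\U(V)$. A neat congruence subgroup of $G(F)$ acts freely on the unit ball of $\C^p$. The quotient $S$ is a smooth projective variety with a model over a number field. We call it a \emph{ball quotient}.

\subsection{} Write $N^cH^k(S,\Q)$ for the space of classes supported in codimension at least $c$. Bergeron, Millson and Moeglin \cite{BMM} identified this space in terms of Hodge types when $2k-c<p+1$. They obtained the Hodge and Tate conjectures in every codimension $n\notin\,]\frac p3,\frac{2p}3[$. The Tate conjecture for $p=2$, which lies outside this range, goes back to Blasius and Rogawski \cite{BR}.

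Let $M^cH^k(\overline S,\Q_\ell)$ be the largest subspace of the \'etale cohomology that is stable under an open subgroup of the Galois group and whose Hodge--Tate weights, at all places above $\ell$, lie in $[c,k-c]$. Here $\Q_\ell(-1)$ has weight $1$. This subspace contains $N^cH^k(S,\Q)$, by resolution of singularities and Faltings' theorem \cite{Fa}. The generalized Tate conjecture, in its Hodge--Tate form, says that it contains nothing more.

\begin{thm}\label{T:main}
Let $S$ be a ball quotient of dimension $p$ and let $\ell$ be any prime. Let $k,c\geq0$ satisfy $2k-c\leq p+1$ or $k+c\geq 2p-1$. Then
\[
N^cH^k(S,\Q)\otimes\Q_\ell=M^cH^k(\overline S,\Q_\ell).
\]
\end{thm}

\begin{cor}\label{C:tate}
Let $n\in[0,p]\setminus\,]\frac{p+1}{3},\frac{2p-1}{3}[$. Every Tate class in $H^{2n}(\overline S,\Q_\ell(n))$ is algebraic. On a suitable congruence cover it is a polynomial in divisor classes.
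\end{cor}

\noindent{\it Remarks.} 1. The line $2k-c=p+1$ gives new cases for every $p\geq4$. The corollary gives two new codimensions when $p\equiv2 \pmod 3$ and $p\geq5$. For $p=5$ it is the full Tate conjecture.

2. Absolute Hodge classes are Tate classes, so they are algebraic in the same range.

3. In the arXiv version of \cite{BMM} the Tate conjecture is deduced from the assertion that algebraic classes span all of $H^{n,n}$ when $3n\leq p$. That assertion fails already for $n=1$, see \S\ref{H11}. We do not use it, and our argument also proves the Tate conjecture in the range stated there.

\subsection{A general theorem}\label{general}
Theorem \ref{T:main} comes from a result that has no restriction on the degree. Let $H^\bullet$ be the direct limit of the complex cohomology of the Shimura varieties $S_K$ of $G$. Let $\cR\subset H^\bullet$ be the subalgebra generated by $H^0$ and $H^1$. Let $\cD=\bigoplus\cD^n$, with $\cD^n\subset H^{2n}$, be the subalgebra generated by $H^0$ and the divisor classes. We shall see that $\cD\subset\cR$ and that $\cD$ contains the classes of the special cycles.

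The group $G(\A_f)$ acts semisimply on $H^\bullet$, with isotypic components $H^\bullet[\pi_f]$. Each $\pi_f$ that occurs has an Arthur parameter
\[
\Psi=\mu_1\boxtimes R_{n_1}\boxplus\dots\boxplus\mu_r\boxtimes R_{n_r},
\]
where $\mu_i$ is a cuspidal representation of $\GL_{d_i}(\A_E)$ and $R_n$ is the $n$-dimensional irreducible representation of $\SL_2(\C)$. One summand $\mu\boxtimes R_N$ is \emph{distinguished}, and the lowest degree in which $\pi_f$ occurs is $k=m-N$ (Proposition \ref{P:block}). If $\mu$ is a Hecke character, then $\pi_f$ is the finite part of a unique cohomological automorphic representation $\pi$.

We say that $\pi_f$ is \emph{polar} if $\mu$ is a Hecke character and the complete standard $L$-function $L(s,\pi\times\mu^{-1})$ has a pole at $s=\frac{N+1}2$. We let $T^n$ be the sum of the spaces $H^{2n}[\pi_f]$ for which $\mu$ is a Hecke character of finite order.

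\begin{thm}\label{T:general}
\begin{enumerate}
\item For every $n$, the space $T^n$ is spanned by rational Hodge classes, and it consists of Tate classes for every $\ell$. At a fixed level it is the whole space of Tate classes for a set of primes $\ell$ of positive density. This holds for every $\ell$ if $\min(n,p-n)<3m/8$.
\item We have $H^k[\pi_f]\cap\cR\neq0$ if and only if $\pi_f$ is polar. In that case $H^\bullet[\pi_f]\subset\cR$. If moreover $\mu$ has finite order, then $H^\bullet[\pi_f]\subset\cD$, so these classes are algebraic.
\item Suppose that $\mu$ is a Hecke character and that $n_i\leq N+1$ for all $i$. Suppose that $L(\frac12,\mu_i\otimes\mu^{-1})\neq0$ whenever $n_i=N+1$. Then $\pi_f$ is polar.
\end{enumerate}
\end{thm}

\noindent{\it Remarks.} 1. For the ball, the general theorem of \cite{BMM} concerns primitive classes of type $(a,b)$ with $\max(a,b)<N$. This inequality forces $\mu$ to be a character and all the other $n_i$ to be smaller than $N$.

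2. The hypothesis on the $n_i$ in (3) holds when all of them equal $1$. So, for the primes in (1), the Tate conjecture holds for the tempered part of the middle cohomology of a ball quotient of any dimension.

\medskip
The interval in Corollary \ref{C:tate} cannot be shortened by using divisors and special cycles.

\begin{thm}\label{T:sharp}
Let $V$ be any Hermitian space as above and let $n\in\,]\frac{p+1}{3},\frac{2p-1}{3}[$. Some ball quotient attached to $V$ carries a nonzero rational Hodge class of codimension $n$ that is a Tate class for every $\ell$, does not lie in $\cR$, and is orthogonal to $\cR$. In particular it has intersection number zero with every special cycle and every product of divisors, on every congruence cover.
\end{thm}

These classes come from a vanishing central $L$-value. Such values are known to obstruct theta lifting, see \cite{GRS} for $\U(3)$. The failure of special cycles to span the cohomology of orthogonal groups in higher degrees is discussed in \cite{BMM2}. The point of Theorem \ref{T:sharp} is that the missing classes are Hodge and Tate classes, and that they appear at the first possible codimension.

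The Hodge conjecture for CM abelian varieties was recently proved in \cite{OAI}. It gives the following extension of the result of \cite{BMM}, which is the case of a single factor.

\begin{cor}\label{C:prod}
Let $Y=S_1\times\dots\times S_t\times A$, where the $S_i$ are ball quotients, possibly for different CM fields, and $A$ is a CM abelian variety. If $3n\leq\min_i\dim S_i$, then the Hodge conjecture holds on $Y$ for cycles of codimension $n$ and for cycles of dimension $n$.
\end{cor}

We do not reach the Hodge and Tate conjectures in all codimensions. We know no cycles that represent the classes of Theorem \ref{T:sharp}. Also, when $\mu$ is not a character we can exclude Tate classes but not Hodge classes. So for a single ball quotient our range for the Hodge conjecture remains that of \cite{BMM}.

\subsection{Organisation of the paper}
The proof has four steps. Part 1 contains the first, a computation in the Fock model. It shows that the splitting character of a theta lift dictates the signature of the auxiliary space at \emph{every} real place.

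The second and third steps are in Part 2. We identify the Galois representation on each Hecke component, and its irreducibility removes the components where $\mu$ is not a character. We then write polar classes as sums of products of theta one-forms and pair these one-forms into divisor classes. The factorization of theta forms and the use of Howe's harmonics are taken from \cite{BMM}. Theta one-forms of arbitrary CM type are studied in \cite{Liu} and used in \cite{OAI}.

The last step, in Part 3, uses the multiplicity formula to construct the classes of Theorem \ref{T:sharp}.

\subsection{}\label{status}
Like \cite{BMM}, this paper rests on the endoscopic classification. The form that we use is stated, with its sources, as Theorem \ref{T:amf}. The last missing ingredient of that theory was the twisted weighted fundamental lemma, see \cite{AGIKMS}; it is proved in the preprint \cite{HD}. The preprint \cite{OAI} is used only for Corollary \ref{C:prod}.

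\part{Local computations}

\section{Cohomological representations and the Fock model}

\subsection{Notations}\label{cohrep}
In this section $V=V_+\oplus V_-$ is a complex Hermitian space of signature $(p,1)$ or $(m,0)$, and $K_\infty=\U(V_+)\times\U(V_-)$. In the first case the holomorphic tangent space of the ball is $V_+\otimes V_-^*$.

The irreducible unitary representations of $\U(p,1)$ with nonzero $(\g,K_\infty)$-cohomology are the $A^{a,b}$ with $a,b\geq0$ and $a+b\leq p$, see \cite[Ch.~VI]{BW}. The representation $A^{a,b}$ contains the $K_\infty$-type $V(a,b)\subset\wedge^{a,b}\p$ of highest weight
\[
(\underbrace{1,\dots,1}_a,0,\dots,0,\underbrace{-1,\dots,-1}_b\,;\,b-a).
\]
Its cohomology is a line in each bidegree $(a+j,b+j)$ with $0\leq j\leq p-a-b$, and is zero otherwise. Put $N=m-2n$. If $N>1$, the Langlands parameter of $A^{n,n}$ restricted to $\C^\times$ is the sum of $|\cdot|_\C^{\pm(N-1)/2}$ and of unitary characters. If $N=1$, then $A^{n,n}$ is a discrete series.

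\subsection{The Fock model}\label{fock}
Let $W$ be a complex Hermitian space of dimension $k$, and let $\chi(z)=(z/\bar z)^t$ with $t\in\frac k2+\Z$. These data define a Weil representation of $\U(V)$ on a polynomial Fock space $\cP$. Put
\[
a=\tfrac k2-t,\qquad b=\tfrac k2+t,
\]
and write the signature of $W$ as $(a+u,b-u)$. We order the two entries of a signature so that the following holds \cite[\S4]{BMM}. The group $\U(V_+)$ acts on $\cP$ by $\det^u$ times a natural action, and each highest weight of the natural action has at most $a+u$ positive entries and at most $b-u$ negative entries.

We call $(W,\chi)$ \emph{adapted} if $u=0$. If it is adapted and $V$ has signature $(p,1)$, there is a cocycle
\[
\psi_{a,b}\in\Hom_{K_\infty}(\wedge^{a,b}\p,\cP),
\]
see \cite[\S5]{BMM}. These cocycles are multiplicative. Under the identification of the Fock space of $W\oplus W'$ with $\cP\otimes\cP'$, we have $\psi_{a+a',b+b'}=\pm\psi_{a,b}\wedge\psi_{a',b'}$.

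\begin{lem}\label{L:fock}
Assume that $k\leq p$.
\begin{enumerate}
\item Let $V$ be definite. If $\cP^{\U(V)}\neq0$, then $(W,\chi)$ is adapted and $\cP^{\U(V)}=\mathcal U(\mathfrak u(W)_\C)\cdot1$.
\item Let $V$ have signature $(p,1)$ and let $a,b\geq0$. If $V(a,b)$ occurs in $\cP$, then $(W,\chi)$ is adapted and
\[
\Hom_{K_\infty}(V(a,b),\cP)=\mathcal U(\mathfrak u(W)_\C)\cdot\psi_{a,b}|_{V(a,b)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the natural action contains $\det^{-u}$. Its highest weights have at most $k<m$ nonzero entries, so $u=0$. The invariant polynomials are generated by the quadratic ones, and multiplication by these is part of the action of $\mathfrak u(W)_\C$.

In (2) the natural action contains the highest weight of $V(a,b)$ for $\U(V_+)$, with $u$ subtracted from every entry. If $u>0$, this weight has at least $p-a\geq b>b-u$ negative entries. If $u<0$, it has at least $p-b\geq a>a+u$ positive entries. Hence $u=0$. The displayed equality is then the generation theorem of \cite[\S5]{BMM}, which rests on \cite[Proposition 3.1]{Howe}.
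\end{proof}

\part{The geometry of Shimura varieties}

\section{Shimura varieties and their cohomology}

\subsection{Notations}
Fix an embedding $\tau_0:E\to\C$ above $v_0$. For a neat compact open subgroup $K\subset G(\A_f)$, let $S_K$ be the Shimura variety over $E$ defined by $h(z)=\mathrm{diag}(1_p,\bar z/z)$. Every ball quotient is a connected component of some $S_K$. Let $L$ be the class of the canonical bundle. Matsushima's formula gives $H^j[\pi_f]=H^j(\pi_f)\otimes\pi_f$ with
\[
H^j(\pi_f)=\bigoplus_{a,b}\mathrm m(A^{a,b}\otimes\pi_f)\,H^j(\g,K_\infty;A^{a,b}).
\]
Here $\mathrm m$ is the automorphic multiplicity, and the trivial representation is understood at the definite places. A $G(\A_f)$-submodule of $H^j$ is the sum of its intersections with the $H^j[\pi_f]$.

We note that $L\in\cR$. There is a nonzero holomorphic one-form $\alpha$ at some level \cite[Ch.~VIII]{BW}, and $\int\alpha\wedge\bar\alpha\wedge L^{p-1}\neq0$. So the $G(\A_f)$-invariant component of $\alpha\wedge\bar\alpha$ is a nonzero multiple of $L$.

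\subsection{Segments}
Let $\mu$ be a conjugate self-dual cuspidal representation of $\GL_d(\A_E)$. Let $N\geq1$ and $k=m-N$. Suppose that at each embedding $\tau:E\to\C$ the parameter of $\mu$ is a sum of distinct characters $(z/\bar z)^t$ with $t\in\frac k2+\Z$. We call the $d$ integers $a=\frac k2-t$ the \emph{weights} of $\mu\boxtimes R_N$ at $\tau$. We call the intervals of integers
\[
[a,a+N-1]=[a,p-b],\qquad b=k-a,
\]
its \emph{segments} at $\tau$. The integers $b$ are the weights at $\bar\tau$. The next proposition is proved in \S\ref{pfblock}.

\begin{prop}\label{P:block}
Let $\pi_f$ occur in $H^\bullet$ and let $\Psi$ be its parameter. At each $\tau$, the segments of the summands of $\Psi$ form a partition of $[0,p]$. There is a unique summand $\mu\boxtimes R_N$ such that $\mathrm m(A^{a,b}\otimes\pi_f)=1$ if $[a,p-b]$ is one of its segments at $\tau_0$, and $\mathrm m(A^{a,b}\otimes\pi_f)=0$ otherwise.
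\end{prop}

This is the distinguished summand. Put $k=m-N$. The nonzero spaces $H^\bullet(\pi_f)$ are the
\[
H^{k+2j}(\pi_f)=L^jH^k(\pi_f),\qquad 0\leq j\leq N-1.
\]
Each has dimension $d$. Its Hodge types are the $(a+j,b+j)$, where $a$ runs over the weights at $\tau_0$.

\subsection{Galois representations}\label{galois}
Fix an isomorphism $\iota:\overline\Q_\ell\to\C$. It identifies $H^\bullet$ with $\ell$-adic cohomology, and so $\mathrm{Gal}(\overline\Q/E)$ acts on each $H^j(\pi_f)$. We use three known results.

(a) There is a semisimple Galois representation $\rho(\mu,k)$ whose geometric Frobenius eigenvalues at almost all places $w$ are $q_w^{k/2}$ times the Satake parameters of $\mu_w$. It is de Rham, and its Hodge--Tate weights at $\iota^{-1}\tau$ are the weights defined above. Moreover $\mu$ is tempered. See \cite[Theorem 2.1.1]{BLGGT}.

(b) If $d\leq3$, then $\rho(\mu,k)$ is irreducible for all $\ell$ and $\iota$. For $d=2$, a reducible $\rho(\mu,k)$ would come from two Hecke characters, contradicting cuspidality. For $d=3$ see \cite[Theorem 2.2.1]{BR}. For any $d$, there are a CM field and a set of primes $\ell$ of density one such that $\rho(\mu,k)$ is irreducible at the conjugation-invariant places of that field above these primes \cite[Theorem 1.7]{PT}. Given finitely many $\mu$, take a Galois CM field containing the corresponding fields, and primes $\ell$ whose Frobenius in it is complex conjugation. We get a set of $\ell$ of positive density for which all these representations are irreducible, for every $\iota$.

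(c) Put
\[
\rho_\Psi=\bigoplus_i\bigoplus_{j=0}^{n_i-1}\rho(\mu_i,m-n_i)(-j).
\]
For almost all places $w$ above primes that split completely in $E$, the characteristic polynomial of $\rho_\Psi(\mathrm{Frob}_w)$ annihilates the action of $\mathrm{Frob}_w$ on $H^\bullet(\pi_f)$. This is the congruence relation \cite{Wed,Wu}, normalized as in \cite{Ko}. It applies because the product of $S_K$ with a Shimura variety of dimension zero is of PEL type \cite{RSZ}.

The following statement is a weak form of Kottwitz's conjecture \cite{Ko}. The way we derive it from (c) follows Nekov\'a\v r \cite{Nek}.

\begin{prop}\label{P:gal}
Let $\mu\boxtimes R_N$ be the distinguished summand of $\pi_f$ and let $0\leq j\leq N-1$. The semisimplification of $H^{k+2j}(\pi_f)$ is isomorphic to $\rho(\mu,k)(-j)$ on an open subgroup of the Galois group.
\end{prop}

\begin{proof}
Let $X$ be this semisimplification. Choose an open subgroup that fixes the Galois closure of $E$ and whose image in $\GL(X)\times\GL(\rho_\Psi)$ has connected Zariski closure $\mathcal G$. The group $\mathcal G$ is reductive. By (c) and Chebotarev's theorem, the characteristic polynomial of $\rho_\Psi(g)$ annihilates the action of $g$ on $X$, for all $g\in\mathcal G$. So every character of a maximal torus of $\mathcal G$ that occurs in $X$ occurs in $\rho_\Psi$.

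The Hodge--Tate grading at $\iota^{-1}\tau_0$ defines a cocharacter of $\mathcal G$ over $\C_\ell$, which we may take in this torus. The segments partition $[0,p]$, so its weights on $\rho_\Psi$ are $0,1,\dots,p$, each once. It therefore separates the characters of the torus in $\rho_\Psi$. Hence the character of $X$ is determined by its Hodge--Tate weights. By the comparison theorem \cite{Fa} and Proposition \ref{P:block}, these weights are the integers $a+j$, each once. They are also the weights of the subrepresentation $\rho(\mu,k)(-j)$ of $\rho_\Psi$. The two representations of $\mathcal G$ thus have the same character.
\end{proof}

\begin{lem}\label{L:weights}
Assume that $\rho(\mu,k)$ is irreducible. Assume that $H^k(\pi_f)$ has a nonzero subspace, stable under an open subgroup, all of whose Hodge--Tate weights lie in $[c,k-c]$. Then the weights of $\mu\boxtimes R_N$ at every $\tau$ lie in $[c,k-c]$, and $(d-1)N\leq k-2c$.
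\end{lem}

\begin{proof}
By Proposition \ref{P:gal}, the restriction of $\rho(\mu,k)$ to some open normal subgroup has an irreducible constituent with all weights in $[c,k-c]$. By Clifford theory the other constituents are its conjugates. Conjugation permutes the places above $\ell$, so they have the same property. The $d$ segments at $\tau_0$ are disjoint and of length $N$, so their left endpoints differ by at least $N$.
\end{proof}

\subsection{Proof of Theorem \ref{T:general}(1)}\label{pftate}
If $\mu$ is a character of finite order, then all its weights equal $k/2$. In that case $H^{2n}(\pi_f)$ is zero or a line of type $(n,n)$, and it consists of Tate classes by Proposition \ref{P:gal}.

Conversely, suppose that $H^{2n}(\pi_f)$ contains a nonzero Tate class and that $\rho(\mu,k)$ is irreducible. Then $k$ is even, and Lemma \ref{L:weights} applies with $c=k/2$. It gives $d=1$ and shows that $\mu$ is trivial at infinity. So $\mu$ has finite order.

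At a fixed level only finitely many $\mu$ occur, so \S\ref{galois}(b) provides the set of primes. If $\min(n,p-n)<3m/8$, then $N>m/4$, so $d\leq3$ and every prime works. For such a prime, the space of Tate classes in $H^{2n}(S_K,\Q)\otimes\overline\Q_\ell$ is carried onto $(T^n)^K$ by \emph{every} isomorphism $\iota$. Hence $(T^n)^K$ is stable under $\mathrm{Aut}(\C)$ and is defined over $\Q$. \qed

\medskip
The case $n=1$ holds for all $\ell$, since $m\geq3$. Together with the Lefschetz $(1,1)$ theorem it shows that \emph{the Tate classes in $H^2$ are exactly the elements of $T^1=\cD^1$}.

\section{The global theta correspondence}

\subsection{Notations}\label{theta}
A \emph{pair} $(W,\chi)$ of dimension $k$ consists of a Hermitian space $W$ over $E$ of dimension $k$ and a unitary Hecke character $\chi$ of $E$ whose restriction to $\A^\times$ is $\epsilon_{E/F}^k$. With the usual auxiliary choices, it defines a Weil representation of $G(\A)\times\U(W)(\A)$ and theta functions $\theta_\phi(g,h)$, see \cite[\S7]{BMM}. The character $\chi$ fixes the splitting over $G(\A)$.

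Let $\pi$ be an irreducible automorphic representation of $G(\A)$. It is cuspidal because $G$ is anisotropic. We say that $\pi$ \emph{lifts to} $(W,\chi)$ if one of the functions
\[
B(\phi,f)(h)=\int_{G(F)\backslash G(\A)}\theta_\phi(g,h)\overline{f(g)}\,dg,\qquad f\in\pi,
\]
is nonzero. Let $L(s,\pi\times\chi^{-1})$ be the complete standard $L$-function of the doubling method. We use the following facts.

\begin{enumerate}
\item[($\theta$1)] Let $0<k<m$ and $\chi|_{\A^\times}=\epsilon_{E/F}^k$. If $L(s,\pi\times\chi^{-1})$ has a pole at $\frac{m-k+1}2$, then $\pi$ lifts to some pair $(W,\chi)$ of dimension $k$ \cite[\S9]{Ya}.
\item[($\theta$2)] Suppose that $\pi$ lifts to $(W,\chi)$, of dimension $0<k\leq2m$, and to no smaller member of the Witt tower of $W$. If $k<m$, then $L(s,\pi\times\chi^{-1})$ has a pole at $\frac{m-k+1}2$. If $k\geq m$, it does not vanish at $\frac{k-m+1}2$. This is the Rallis inner product formula \cite{Ya,GQT}.
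\item[($\theta$3)] Suppose that $\pi$ lifts to $(W,\chi)$, of dimension $0\leq k<m$, and to no smaller member of the tower. Then $\chi\boxtimes R_{m-k}$ is a summand of the parameter of $\pi$.
\end{enumerate}

To see ($\theta$3), note that the lift is cuspidal by the tower property. Its constituents therefore have Arthur parameters \cite[Theorem 2.1]{CZ}. By the unramified theta correspondence, the parameter of $\pi$ agrees almost everywhere with the sum of $\chi\boxtimes R_{m-k}$ and a twist of such a parameter. Strong multiplicity one \cite{JS} gives the claim.

\subsection{Proof of Theorem \ref{T:general}(3)}
Outside a finite set $\Sigma$ of places,
\[
L^\Sigma(s,\pi\times\mu^{-1})=\prod_i\prod_{j=0}^{n_i-1}L^\Sigma\Big(s-\frac{n_i-1}2+j,\ \mu_i\otimes\mu^{-1}\Big).
\]
Take $s=\frac{N+1}2$. The distinguished summand contributes $\zeta_E^\Sigma$ at $1,2,\dots,N$, hence a pole. The other factors are evaluated at real points $\geq1$, where they do not vanish \cite{JS0,JS}, or at $\frac12$ when $n_i=N+1$. At $\frac12$ they do not vanish by hypothesis, since the omitted local factors of a tempered representation are finite there. So the partial $L$-function has a pole. Local factors have no zeros, so the complete $L$-function has a pole too. \qed

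\subsection{Theta classes}\label{thetaclasses}
Choose a complex embedding above each real place, $\tau_0$ above $v_0$. Call a pair \emph{adapted} if it is adapted at every real place in the sense of \S\ref{fock}. Let $(a,b)$ be its signature at $v_0$. Let $\psi_W$ be the tensor product of $\psi_{a,b}$ and of the vectors $1$ at the other real places. For each finite Schwartz function $\phi_f$, the map $g\mapsto\theta_{\psi_W\otimes\phi_f}(g,1)$ is a closed form of type $(a,b)$ on some $S_K$. The classes of these forms span a $G(\A_f)$-submodule
\[
\Theta(W,\chi)\subset H^{a,b}.
\]
If $\pi_f$ occurs in it, then some cohomological automorphic representation with finite part $\pi_f$ lifts to $(W,\chi)$.

Weil representations, theta functions and the cocycles $\psi_{a,b}$ are all multiplicative. So for adapted pairs
\begin{equation}\label{E:mult}
\Theta(W\oplus W',\chi\chi')=\Theta(W,\chi)\cdot\Theta(W',\chi').
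\end{equation}
Every orthogonal decomposition $W=W_1\oplus\dots\oplus W_k$ of an adapted pair into lines comes from adapted pairs $(W_j,\chi_j)$ with $\prod\chi_j=\chi$. Indeed, choose $\chi_1,\dots,\chi_{k-1}$ with the infinity types prescribed by the signs of the lines, and solve for $\chi_k$. In particular $\Theta(W,\chi)\subset\cR$.

\begin{prop}\label{P:div}
Let $(W,\chi)$ be an adapted pair of dimension $k\geq1$.
\begin{enumerate}
\item On each element of $\Theta(W,\chi)$, an open subgroup of the Galois group acts through the character $\rho(\chi,k)$ attached to $\chi|\cdot|^{-k/2}$.
\item If both entries of the signature of $W$ are at least $c$ at every real place, then $\Theta(W,\chi)\subset\cD^c\cdot H^{k-2c}$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{E:mult} it suffices to prove (1) for a line. If $\pi_f$ occurs in $\Theta(W,\chi)\subset H^1$, its distinguished summand has $N=p$. By ($\theta$3) its parameter contains $\chi\boxtimes R_p$. Since $2p>m$, these two summands coincide. Now apply Proposition \ref{P:gal}.

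For (2), weak approximation gives a decomposition into lines in which $W_{2j-1}$ and $W_{2j}$ have opposite signs at every real place, for $j\leq c$. Then $\chi_{2j-1}\chi_{2j}$ is trivial at infinity, so it has finite order. By (1), the space $\Theta(W_{2j-1}\oplus W_{2j},\chi_{2j-1}\chi_{2j})$ consists of Tate classes in $H^2$. It lies in $\cD^1$ by \S\ref{pftate}. We conclude by \eqref{E:mult}.
\end{proof}

\begin{prop}\label{P:polar}
Let $\pi_f$ be polar, with distinguished summand $\chi\boxtimes R_N$ and $k=m-N\geq1$. There is an adapted pair $(W,\chi)$ of dimension $k$ such that $H^k[\pi_f]\subset\Theta(W,\chi)$.
\end{prop}

\begin{proof}
Write $\pi=A^{a,b}\otimes\pi_f$, where $a$ is the weight of $\chi\boxtimes R_N$ at $\tau_0$. By ($\theta$1), $\pi$ lifts to a pair $(W,\chi)$ of dimension $k\leq p$. So $V(a,b)$ occurs in the Fock space at $v_0$, and the trivial representation occurs at the other real places. By Lemma \ref{L:fock} the pair is adapted.

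Choose $\phi$ and $f$ with $B(\phi,f)\neq0$. By continuity we may take the Archimedean part of $\phi$ in the polynomial Fock space and $f$ to be $K_\infty$-finite. The $K_\infty$-type $V(a,b)$ generates $A^{a,b}$, and $B$ is $G$-invariant. So we may take $f$, and then $\phi$, of type $V(a,b)$ at $v_0$ and invariant at the other real places. By Lemma \ref{L:fock}, $\phi$ is a sum of vectors $Z\psi_W(e)\otimes\phi_f$. Here $e\in V(a,b)$, and $Z$ lies in the enveloping algebra of $\U(W)$ at infinity.

The element $Z$ acts on $B(\phi,f)$ as a differential operator in $h$. Hence some function $B(\psi_W(e)\otimes\phi_f,f)$ is nonzero. By real approximation $\U(W)(F)\,\U(W)(\A_f)$ is dense in $\U(W)(\A)$, so this function is nonzero at some $h\in\U(W)(\A_f)$. Translating $\phi_f$, we may take $h=1$.

Thus the closed form $\theta_{\psi_W\otimes\phi_f}(\cdot,1)$ has a nonzero component in $\Hom_{K_\infty}(\wedge^{a,b}\p,\pi)$. This space consists of harmonic forms, so $\pi_f$ occurs in $\Theta(W,\chi)$. Finally $H^k[\pi_f]$ is irreducible by Proposition \ref{P:block}, because $d=1$.
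\end{proof}

\subsection{Proof of Theorem \ref{T:general}(2)}\label{pfgeneral}
If $k=0$, then $\pi_f$ is polar by (3) and $H^\bullet[\pi_f]\subset H^0[L]$. So let $k\geq1$. If $\pi_f$ is polar, then $H^\bullet[\pi_f]\subset\cR$ by Proposition \ref{P:polar}, since $L\in\cR$. If moreover $\mu$ has finite order, then $W$ has signature $(\frac k2,\frac k2)$ at every real place. Proposition \ref{P:div} then gives $H^\bullet[\pi_f]\subset\cD$.

For $k=1$ and $k=2$ we have $N\geq m-2\geq m/3$. If $k=1$, then $\mu$ is a character and the other summand has $n_i=1$, so $\pi_f$ is polar by (3). Hence $H^1$ is spanned by theta classes of lines, and \eqref{E:mult} gives
\begin{equation}\label{E:R}
\cR\cap H^j=\sum_{(W,\chi)\text{ adapted},\ \dim W=j}\Theta(W,\chi)\qquad(j\geq1).
\end{equation}
If $k=2$ and $\mu$ is a character of finite order, the other summands have $n_i=1$, so $\pi_f$ is polar again. As $\cD^1=T^1$, this shows that $\cD\subset\cR$.

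Conversely, suppose that $H^k[\pi_f]$ meets $\cR$. By \eqref{E:R}, $\pi_f$ occurs in some $\Theta(W,\chi)$ with $\dim W=k$. Let $(a,b)$ be the signature of $W$ at $v_0$. Then $[a,p-b]$ is a segment of the distinguished summand, and $A^{a,b}\otimes\pi_f$ lifts to $(W,\chi)$. Let $k_0\leq k$ be the dimension of its first occurrence in the tower. By ($\theta$3), $\chi\boxtimes R_{m-k_0}$ is a summand of $\Psi$. Its segment at $\tau_0$ has the same centre as $[a,p-b]$ and contains it. Distinct segments are disjoint, so $\mu=\chi$ and $k_0=k$. By ($\theta$2), $\pi_f$ is polar. \qed

\subsection{Special cycles}\label{special}
Let $W$ be split of dimension $2n$. By the theorem of Kudla and Millson \cite{KM}, in the form given in \cite[\S8 and Appendix C]{BMM}, the classes of the special cycles of codimension $n$ are Fourier coefficients of the functions $h\mapsto[\theta_{\psi_W\otimes\phi_f}(\cdot,h)]$, with $\chi=1$. Such a function is continuous, with values in the cohomology of a fixed $S_K$. Its values lie in $\Theta(W,1)$ on the dense set $\U(W)(F)\,\U(W)(\A_f)$, hence everywhere. By Proposition \ref{P:div}, special cycles have their classes in $\cD$.

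\section{Main Theorem}

\subsection{Proof of Theorem \ref{T:main} and Corollary \ref{C:tate}}
We work on $S_K$ with coefficients in $\overline\Q_\ell\cong\C$. We may assume that $2c\leq k$, since otherwise both sides vanish. We shall prove that
\begin{equation}\label{E:goal}
M^cH^k\subset\cD^c\cdot H^{k-2c}.
\end{equation}
A class on the right is supported in codimension $c$ on a finite cover of $S_K$, and hence on $S_K$ by taking traces. So \eqref{E:goal} gives the theorem. With $k=2n$ and $c=n$ it gives the corollary, because Tate classes lie in $M^nH^{2n}$.

The space $M^cH^k$ is stable under the Hecke algebra, so we may treat each $\pi_f$ separately. Let $k_0$ be the lowest degree of $\pi_f$ and write $k=k_0+2j$. Then $H^k[\pi_f]=L^jH^{k_0}[\pi_f]$ and $k_0+j\leq p$. There is nothing to prove if $j\geq c$. Otherwise put $c_0=c-j$. We have
\[
2k_0-c_0=(2k-c)-3j=3(k_0+j)-(k+c),
\]
and each of our two hypotheses makes this at most $m$. We are reduced to the case where $k=m-N$ is the lowest degree, $1\leq c\leq k/2$ and $2k-c\leq m$. The last inequality reads
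\[
k-c\leq N .
\]

Suppose that $M^cH^k$ meets $H^k[\pi_f]$. From $3k/2\leq 2k-c\leq m$ we get $N\geq m/3$. So $d\leq3$, and $\rho(\mu,k)$ is irreducible for every $\ell$. Lemma \ref{L:weights} gives $(d-1)N\leq k-2c<N$. Thus $\mu$ is a character, and all its weights lie in $[c,k-c]$.

Let $[a,p-b]$ be its segment at $\tau_0$. Every other segment lies in $[0,a-1]$ or in $[p-b+1,p]$. So every other summand has
\[
n_i\leq\max(a,b)\leq k-c\leq N,
\]
and $\pi_f$ is polar by Theorem \ref{T:general}(3). By Proposition \ref{P:polar} we have $H^k[\pi_f]\subset\Theta(W,\mu)$ for an adapted pair. The entries of the signatures of $W$ are the weights of $\mu\boxtimes R_N$, so they are at least $c$. Proposition \ref{P:div} now gives \eqref{E:goal}. \qed

\subsection{Proof of Corollary \ref{C:prod}}
By the hard Lefschetz theorem it suffices to treat codimension $n$. Consider one factor, of dimension $p\geq3n$, and a representation $\pi_f$ that contributes to $H^{a',b'}$ with $a',b'\leq n$. Its distinguished summand has a segment $[a,p-b]$ with $a,b\leq n$. This segment has length $N\geq m-2n>n$, and all other segments have length at most $n$. So $\mu$ is a character and $\pi_f$ is polar. Hence $H^{a',b'}\subset\cR$.

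Let $\alpha$ be a Hodge class of codimension $n$ on $Y$. We may replace the $S_i$ by congruence covers. By the K\"unneth formula we may then assume that $\alpha$ lies in the algebra generated by $H^1(Y)$. That is, $\alpha$ lies in the image of $f^*$, where $f:Y\to\mathrm{Alb}(Y)$ is the Albanese map. Polarizable Hodge structures are semisimple, so $\alpha=f^*\beta$ for a Hodge class $\beta$.

Each nonzero $H^1(\pi_f)$ is a line. So the commutant of the Hecke algebra on $H^1(S_K)$ is commutative, and therefore so is the Mumford--Tate group. Thus $\mathrm{Alb}(Y)$ has complex multiplication, as is known from \cite{Liu}. By \cite{OAI}, every Hodge class on a CM abelian variety is algebraic. So $\beta$ and $\alpha$ are algebraic. \qed

\subsection{A remark on $H^{1,1}$}\label{H11}
Take adapted lines $(W_1,\chi_1)$ and $(W_2,\chi_2)$ that have opposite signs at $v_0$ and the same sign at another real place. Their spaces of theta classes are nonzero \cite[Proposition 4.13]{Liu}. Choose nonzero classes $\alpha$ and $\beta$ in them, numbered so that $\alpha$ and $\bar\beta$ are holomorphic one-forms. The group $G(F)$ is dense in $\U(p,1)$ and $p\geq2$. So, as in \cite{Cl}, we may translate $\beta$ to get $\alpha\wedge\bar\beta\neq0$. Then
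\[
\int\alpha\wedge\beta\wedge\bar\alpha\wedge\bar\beta\wedge L^{p-2}\neq0,
\]
and $\alpha\wedge\beta$ is a nonzero class of type $(1,1)$. The character $\chi_1\chi_2$ has infinite order, so this is not a Tate class, by Proposition \ref{P:div}(1). Therefore divisors do not span $H^{1,1}$.

\part{Automorphic forms}

\section{The multiplicity formula}

\subsection{Notations}
We consider parameters $\Psi=\boxplus_{i=1}^r\mu_i\boxtimes R_{n_i}$ in which $\mu_i$ is conjugate self-dual of sign $(-1)^{m-n_i}$, and whose segments partition $[0,p]$ at every $\tau$. For a character, the sign condition says that $\mu_i|_{\A^\times}=\epsilon_{E/F}^{m-n_i}$. Let $A_\Psi=\{\pm1\}^r$, let $\delta_i$ be its coordinate characters, and let $z=(-1,\dots,-1)$. Arthur's sign character $\epsilon_\Psi$ of $A_\Psi$ is trivial on $z$. We normalize the Hasse invariants $e(V_v)=\pm1$ so that their product is $1$ and $G(F_v)$ is quasi-split at each finite place where $e(V_v)=1$.

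We quote the following theorem. The global formula is in \cite[\S2.3]{MR1}, which builds on \cite{Mok,AGIKMS}; see also \cite{CZ} for another treatment of anisotropic groups. The $p$-adic packets are multiplicity free by \cite{Moe,MR1}. Assertion (1) is the description of Adams--Johnson packets \cite{AMR,MR2}, and (2) is in \cite{MR1}.

\begin{thm}\label{T:amf}
The part of $L^2(G(F)\backslash G(\A))$ with the infinitesimal character of the trivial representation is a direct sum indexed by the parameters $\Psi$ above. For each place $v$ there is a finite set $\Pi(\Psi_v)$ of irreducible unitary representations of $G(F_v)$. Each member $\pi_v$ carries a character $\eta_{\pi_v}$ of $A_\Psi$ with $\eta_{\pi_v}(z)=e(V_v)$. The part indexed by $\Psi$ is the multiplicity free sum of the representations $\otimes\pi_v$, with $\pi_v\in\Pi(\Psi_v)$ almost always unramified, such that $\prod_v\eta_{\pi_v}=\epsilon_\Psi$. Moreover:
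\begin{enumerate}
\item At a real place other than $v_0$ the packet consists of the trivial representation. At $v_0$ it consists of the $A^{a,b}$ such that $[a,p-b]$ is a segment at $\tau_0$. If this segment belongs to the $i$-th summand, the character is $\eta_0\delta_i$, where $\eta_0$ depends only on $\Psi$.
\item Suppose that all the $\mu_i$ are characters and that $v$ is finite. If $v$ splits in $E$, the packet is the representation with the Langlands parameter attached to $\Psi_v$. If not, it consists of the Aubert duals of the members of the tempered packet obtained by letting the $R_{n_i}$ be representations of the Weil--Deligne $\SL_2$. It is nonempty if $e(V_v)=1$. If the $\mu_{i,v}$ are pairwise distinct, every character $\eta$ with $\eta(z)=e(V_v)$ occurs.
\end{enumerate}
\end{thm}

\subsection{Proof of Proposition \ref{P:block}}\label{pfblock}
The representation $\pi_f$ determines $\Psi$ by strong multiplicity one. It then determines the characters $\eta_{\pi_v}$ for all $v\neq v_0$. The condition $\prod_v\eta_{\pi_v}=\epsilon_\Psi$ thus prescribes $\eta_{\pi_{v_0}}$. By (1), it is satisfied exactly by the segments of one summand. \qed

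\section{Hodge classes orthogonal to divisors}

\subsection{A parameter}\label{param}
Let $n$ satisfy $p+2\leq3n$ and $2n\leq p$. Put $N=m-2n$, so that $1\leq N\leq n-1$. We shall use a parameter of the form
\[
\Psi=(1\boxtimes R_N)\boxplus(\xi\boxtimes R_{N+1})\boxplus(\xi^{-1}\boxtimes R_{N+1})\boxplus\nu_1\boxplus\dots\boxplus\nu_{2(n-N-1)},
\]
where $\xi$ and the $\nu_j$ are Hecke characters. We take $\xi|_{\A^\times}=\epsilon_{E/F}$ and $\xi(z)=(z/\bar z)^{N+1/2}$ at each chosen complex embedding. The first three summands then have the segments
\[
[n,p-n],\qquad[n-N-1,n-1],\qquad[p-n+1,p-n+N+1].
\]
We choose the infinity types of the $\nu_j$ to fill the rest of $[0,p]$, with $\nu_j|_{\A^\times}=\epsilon_{E/F}^p$.

We are free to modify these characters at the finite non-split places. Indeed, the product of the groups $\U(1)(F_v)$ over all non-split $v$ is compact, and it embeds in $\U(1)(F)\backslash\U(1)(\A)=\A_E^\times/E^\times\A^\times$. So each of its characters extends to that quotient. We can therefore twist at finitely many non-split places without changing the other non-split components.

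We use this freedom twice. First, fix a finite non-split place $v_1$. We make all the characters in $\Psi$ pairwise distinct at $v_1$ and at each finite place where $e(V_v)=-1$.

Second, we arrange that $\xi$ has root number $-1$. Use an additive character of $\A_E/(E+\A)$. The split places then contribute $1$ to the root number. At an inert place of odd residue characteristic the local root number changes sign when the exponent of the conductor goes from $0$ to $1$ \cite[\S3]{GGP}. So a twist at one further inert place fixes the sign. Since $\xi^{-1}$ is the Galois conjugate of $\xi$, the functional equation gives
\begin{equation}\label{E:zero}
L(\tfrac12,\xi)=L(\tfrac12,\xi^{-1})=0.
\end{equation}

By Theorem \ref{T:amf}(2) all local packets are nonempty. Take $\pi_{v_0}=A^{n,n}$, and choose any members at the places other than $v_0$ and $v_1$, almost all unramified. The character of $A_\Psi$ that is then required at $v_1$ takes the value $e(V_{v_1})$ on $z$, so it occurs. We obtain an automorphic representation $\pi=A^{n,n}\otimes\pi_f$ whose distinguished summand is $1\boxtimes R_N$. In particular $H^{2c}[\pi_f]$ is a nonzero subspace of $T^c$ for $n\leq c\leq p-n$.

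\begin{lem}\label{L:vanish}
Let $\chi$ be a Hecke character of $E$ of finite order, trivial on $\A^\times$. Let $s_1\in\frac{N+1}2+\Z$ with $0<s_1\leq\frac{N+1}2$. Then $L(s,\pi\times\chi^{-1})$ is holomorphic at $s_1$. It vanishes there if $s_1<\frac{N+1}2$.
\end{lem}

\begin{proof}
Let $\Lambda(s)=\prod_v\Lambda_v(s)$ be the complete $L$-function of $\Psi\otimes\chi^{-1}$. It is a product of shifted complete Hecke $L$-functions, and it is entire if $\chi\neq1$. If $\chi=1$, its poles come from the factors $\zeta_E(s+j)$ with $|j|\leq\frac{N-1}2$. They have order at most $2$. Each of the summands $\xi^{\pm1}\boxtimes R_{N+1}$ contributes the factors $L(s+j,\xi^{\pm1})$ with $j=-\frac N2,\dots,\frac N2$, and at $s=s_1$ one of these is the central value. By \eqref{E:zero}, $\Lambda(s)$ is holomorphic at $s_1$ in all cases.

We now examine the ratios
\[
Q_v(s)=L(s,\pi_v\times\chi_v^{-1})/\Lambda_v(s),
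\]
almost all of which equal $1$. The local factors of the doubling method are multiplicative along Langlands data, and those of tempered representations have no poles for $\mathrm{Re}(s)>0$ \cite{Ya}. So in that half-plane the numerator has the same poles as the $L$-factor of the Langlands parameter of $\pi_v$, twisted by $\chi_v^{-1}$.

Let $v$ be finite. The semisimplification of the Langlands parameter depends only on the cuspidal support, which the Aubert involution preserves. By Theorem \ref{T:amf}(2) it is therefore the sum of the characters $\mu_{i,v}|\cdot|^{j-(n_i-1)/2}$ with $0\leq j<n_i$. After twisting by $\chi_v^{-1}$, the $L$-factor of this sum is $\Lambda_v$. Adding a monodromy operator can only remove poles. Hence $Q_v$ is holomorphic at $s_1$.

Let $v$ be real. Then $\chi_v=1$, and $\Lambda_v$ contains the factor $\Gamma_\C(s-\frac{N-1}2)$. At $v_0$, by \S\ref{cohrep}, the poles of the numerator in $\mathrm{Re}(s)>0$ are among those of this factor. So $Q_{v_0}$ is holomorphic at $s_1$. At a real place $v\neq v_0$ the representation $\pi_v$ is tempered, so the numerator is holomorphic at $s_1$. Thus $Q_v$ is holomorphic at $s_1$, and it vanishes there if $s_1\leq\frac{N-1}2$. Such a place exists because $F\neq\Q$.
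\end{proof}

\begin{prop}\label{P:notR}
The representation $\pi_f$ does not occur in $\cR$, in any degree.
\end{prop}

\begin{proof}
Suppose that it does. By \eqref{E:R} it occurs in $\Theta(W,\chi)$ for an adapted pair of some dimension $2c$, with
\[
2c\leq 2p-2n=m+N-2 .
\]
The classes in $H^{2c}[\pi_f]$ are Tate classes, so $\chi$ has finite order by Proposition \ref{P:div}(1). The representation $\pi$ lifts to $(W,\chi)$. Let $k_0\leq2c$ be the dimension of its first occurrence in the tower. It is even.

If $k_0<m$, then $\chi\boxtimes R_{m-k_0}$ is a summand of $\Psi$ by ($\theta$3). The only character of finite order in $\Psi$ is the trivial one, so $m-k_0=N$. By ($\theta$2), $L(s,\pi\times\chi^{-1})$ has a pole at $\frac{N+1}2$. This contradicts Lemma \ref{L:vanish}.

If $k_0\geq m$, put $s_1=\frac{k_0-m+1}2$. Then $0<s_1\leq\frac{N-1}2$. Also $s_1\in\frac{N+1}2+\Z$, because $m\equiv N\pmod 2$. By ($\theta$2) the $L$-function does not vanish at $s_1$. This again contradicts Lemma \ref{L:vanish}.
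\end{proof}

\subsection{Proof of Theorem \ref{T:sharp}}
Let $n\in\,]\frac{p+1}3,\frac{2p-1}3[$. Let $X$ be the sum of the components $H^{2n}[\pi_f]\subset T^n$ for which $\pi_f$ does not occur in $\cR$. Apply \S\ref{param} and Proposition \ref{P:notR} to $\min(n,p-n)$. They show that $X\neq0$.

The spaces $T^n$ and $\cR$ are defined over $\Q$. They are stable under multiplication by $H^0$, which acts by twisting with characters of finite order. So $X$ has both properties as well. It therefore contains a nonzero rational class $\alpha$ supported on one connected component of some $S_K$. By Theorem \ref{T:general}(1), $\alpha$ is a Hodge class and a Tate class for every $\ell$. By construction $\alpha\notin\cR$.

Poincar\'e duality pairs $\pi_f$ only with its contragredient, which is its complex conjugate. Since $\cR$ is defined over $\Q$, this conjugate does not occur in $\cR$ either. Hence $\alpha$ is orthogonal to $\cR$. The last assertion of the theorem follows from \S\ref{pfgeneral} and \S\ref{special}. \qed

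\end{document}
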